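\documentclass[12pt,a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[text={6in,8.5in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\FBL}{\operatorname{FBL}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title[A noncommutative Kalton--Roberts theorem]{$K$-spaces and a noncommutative Kalton--Roberts theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quasi-Banach space $X$ is a \emph{$K$-space} if the Hahn--Banach theorem holds for every closed subspace $N$ of a quasi-Banach space $Y$ with $Y/N\simeq X$. We show that a Banach space is a $K$-space whenever Lipschitz maps from expanders into its dual concentrate around their mean. Our main results are: (1) Every $C^*$-algebra is a $K$-space. Moreover, on a von Neumann algebra with no summand of type $\mathrm I_2$, a bounded function on the projections which is additive up to $\varepsilon$ on orthogonal pairs lies within $K\varepsilon$ of a linear functional, with $K$ an absolute constant. (2) The disc algebra is a $K$-space, and the Hardy space $H_p$, $0<p\leq\infty$, is a $K$-space if and only if $p\neq1$. (3) A complemented subspace of a Banach lattice is a $K$-space if and only if its dual has finite cotype.
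\end{abstract}

\maketitle

\section{Introduction}

Local convexity can be lost by adding a single dimension to a Banach space. Kalton \cite{K78}, Ribe \cite{Ribe} and Roberts \cite{Roberts} independently found a quasi-Banach space containing a line on which all continuous functionals vanish, and whose quotient by that line is $\ell_1$. The spaces which cannot play the role of $\ell_1$ here are called \emph{$K$-spaces}. They describe exactly how much of the Hahn--Banach theorem survives without convexity: $X$ is a $K$-space if and only if functionals extend from $N$ to $Y$ whenever $Y$ is a quasi-Banach space and $Y/N\simeq X$. A Banach space $X$ is a $K$-space if and only if every quasi-Banach extension of $X$ by a Banach space is locally convex. The three-space problem for local convexity is therefore the problem of recognizing $K$-spaces.

The known examples come essentially from two papers. In \cite{K78}, Kalton showed that Banach spaces of non-trivial type are $K$-spaces, as are $\ell_p$ and $L_p$ for $0<p<1$. Kalton and Roberts \cite{KR} added the $\mathcal L_\infty$-spaces and their quotients. They did so by proving that an approximately additive function on an algebra of sets is close to an additive one, with an absolute constant. In the other direction, the dual of a Banach $K$-space must have finite cotype, and Kalton asked whether this is sufficient; see \cite[Section 4]{K03} and \cite[Chapter 3]{CC}. The natural test cases are the algebras $\mathcal K(\ell_2)$ and $\mathcal B(\ell_2)$, the disc algebra, $H_\infty$, and general Banach lattices. Neither theorem covers them and, as far as we know, they were undecided.

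Our starting point is the work of Salguero-Alarc\'on, Tradacete and Trejo-Arroyo \cite{STT}, who develop free lattices over quasi-Banach spaces. They single out the lack of a Hahn--Banach theorem as the main obstacle in that setting, and they list exact sequences among the subjects in which Banach space theory needs non-locally convex spaces. The $K$-space property is where these two matters meet. Free Banach lattices will also serve as a tool below.

We settle all the test cases above in the affirmative. For operator algebras we obtain more, namely a noncommutative form of the Kalton--Roberts theorem on set functions. In the case of matrices it reads as follows. Suppose $n\geq3$ and $m$ is a bounded real function on the orthogonal projections of $\mathbb C^n$ such that
\[ |m(p+q)-m(p)-m(q)|\leq\varepsilon \qquad\text{whenever } pq=0. \]
Then there is a self-adjoint matrix $T$ with $|m(p)-\operatorname{tr}(Tp)|\leq K\varepsilon$ for all $p$, where $K$ does not depend on $n$. Thus Gleason's theorem \cite{Gleason} is stable, uniformly in the dimension.

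Section \ref{sec:3} contains the general criterion. Using graphs in this problem is an idea of Kalton and Roberts, who cut sets into pieces and reassembled them along a concentrator. We replace this operation, which needs a Boolean algebra, by vector-valued flows. Their existence is dual to a Poincar\'e inequality of the kind studied in metric geometry. In Section \ref{sec:4} we treat $C^*$-algebras and prove the theorem on projections. Section \ref{sec:5} answers Kalton's question for complemented subspaces of Banach lattices. In those two sections the Poincar\'e inequality comes from Mazur maps, by an argument of Ozawa \cite{Ozawa}. We know of no such map for $L_1/H_1$, and in Section \ref{sec:6} we prove the inequality for this space directly. We then complete the scale of Hardy spaces with the range $0<p<1$. We make no claim about Kalton's question for arbitrary Banach spaces.

\section{Preliminaries}

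\subsection{Quasi-linear functionals and $K$-spaces}
Scalars are real. A complex space is regarded as a real one; recall that the real and complex duals of a complex normed space are isometric.

A quasi-Banach space $X$ is a \emph{$K$-space} if every exact sequence of quasi-Banach spaces $0\to\R\to Y\to X\to0$ splits. A function $F$ from a quasi-normed space $X$ to $\R$ is \emph{quasi-linear} if $F(tx)=tF(x)$ for all $t\in\R$ and there is $Q\geq0$ such that
\[ |F(x+y)-F(x)-F(y)|\leq Q\,(\|x\|+\|y\|),\qquad x,y\in X. \]
The least such $Q$ is denoted $Q(F)$. If $X$ is normed, induction gives
\begin{equation}\label{eq:kterms}
\Big|F\Big(\sum_{i=1}^k x_i\Big)-\sum_{i=1}^kF(x_i)\Big|\leq k\,Q(F)\sum_{i=1}^k\|x_i\|.
\end{equation}
We write $\kappa(X)\leq\kappa$ if for every quasi-linear $F$ on $X$ there is a linear, not necessarily continuous, map $L:X\to\R$ with
\[ |F(x)-L(x)|\leq\kappa\,Q(F)\|x\|,\qquad x\in X. \]
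For a complex space, this estimate applied to $\Re F$ gives the same estimate for complex-homogeneous $F$ and complex-linear $L$, with $2\kappa$ in place of $\kappa$. So our positive results hold over both fields.

We use three classical facts, for which we refer to \cite{K78}, \cite[Chapter 5]{KPR}, \cite[Section 4]{K03} and \cite[Chapter 3]{CC}.
\begin{enumerate}
\item[(K1)] If $\kappa(X_0)<\infty$ for a dense subspace $X_0$ of a quasi-Banach space $X$, then $X$ is a $K$-space.
\item[(K2)] A Banach space containing uniformly complemented copies of $\ell_1^n$ is not a $K$-space. This applies to every Banach space whose dual does not have finite cotype.
\item[(K3)] If $N$ is a closed subspace of a quasi-Banach space $Y$ and $Y/N$ is a $K$-space, then every continuous functional on $N$ extends to $Y$. If in addition $N$ and $Y/N$ are locally convex, then so is $Y$.
\end{enumerate}

\subsection{Expanders}
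Graphs are finite and regular, and may have loops and multiple edges. The vertex set $V$ carries the uniform probability. For a vector-valued function $f$ on $V$, we let $\E f$ be its mean, also viewed as a constant function. We let $(Af)(v)$ be the mean of $f$ over the neighbours of $v$, counted with multiplicity. Given $0<\lambda<1$, the graph is a \emph{$\lambda$-expander} if
\[ \|A-\E\|_{L_2(V)\to L_2(V)}\leq\lambda. \]
Such a graph is connected. For each $\lambda$ there is an integer $d(\lambda)$ such that $d(\lambda)$-regular $\lambda$-expanders with arbitrarily many vertices exist \cite{HLW}.

A map $f$ from $V$ to a normed space is \emph{$t$-Lipschitz} if $\|f(u)-f(v)\|\leq t$ for all adjacent $u,v$. On a $\frac12$-expander, every $t$-Lipschitz map $g$ into a Hilbert space satisfies
\begin{equation}\label{eq:poincare}
\E\|g-\E g\|^2\leq 2\,\E\langle g-Ag,g\rangle\leq t^2.
\end{equation}

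\begin{defi}
A normed space $Z$ is \emph{$(\lambda,\gamma)$-concentrated} if every $1$-Lipschitz map $f$ from a $\lambda$-expander into $Z$ satisfies $\E\|f-\E f\|\leq\gamma$. It is \emph{concentrated} if this holds for some $0<\lambda<1$ and $\gamma<\infty$.
\end{defi}

Being concentrated is an isomorphic invariant and passes to subspaces.

\subsection{Free Banach lattices}\label{ssec:fbl}
The free Banach lattice $\FBL[E]$ over a Banach space $E$ was constructed in \cite{ART}. It contains $E$ isometrically, and every operator from $E$ into a Banach lattice extends to a lattice homomorphism on $\FBL[E]$. We need the following dichotomy from \cite[Section 9]{OTTT}. If $E^*$ has finite cotype, then $\FBL[E]$ is $p$-convex for some $p>1$. Otherwise, $\FBL[E]$ contains uniformly complemented copies of $\ell_1^n$.

\section{$K$-spaces from expanders}\label{sec:3}

\subsection{The criterion}
We begin with a standard consequence of the Hahn--Banach theorem.

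\begin{lemma}\label{lem:HB}
Let $X$ be a normed space, $C\geq0$, and $F:X\to\R$ a function with $F(tx)=tF(x)$ for $t\in\R$. Suppose that $\sum_iF(z_i)\leq C\sum_i\|z_i\|$ for every finite family with $\sum_iz_i=0$. Then there is a linear map $L$ with $|F(x)-L(x)|\leq C\|x\|$ for all $x$.
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the infimum of $\sum_i(F(x_i)+C\|x_i\|)$ over all finite decompositions $x=\sum_ix_i$. Applying the hypothesis to $x,-x_1,-x_2,\dots$ shows that $\rho(x)\geq F(x)-C\|x\|$. So $\rho$ is finite and sublinear, and it dominates a linear map $L$. Then $L(x)\leq F(x)+C\|x\|$. Replacing $x$ by $-x$ gives the other inequality.
\end{proof}

\begin{thm}\label{thm:criterion}
If $X$ is a normed space and $X^*$ is $(\lambda,\gamma)$-concentrated, then $\kappa(X)\leq2d(\lambda)\gamma$. In particular, if the dual of a Banach space is concentrated, then the space and all its quotients are $K$-spaces.
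\end{thm}

\begin{proof}
Put $d=d(\lambda)$ and take a $d$-regular $\lambda$-expander with vertex set $V$. Discard the loops and orient the remaining edges. Given a family $y=(y_e)$ in $X$ indexed by the edges, let
\[ (\dv y)_v=\sum_{e\text{ leaves }v}y_e-\sum_{e\text{ enters }v}y_e. \]
Since the graph is connected, the range of $\dv$ is the space $W$ of all families $(x_v)_{v\in V}$ in $X$ with sum zero. Consider on $W$ the seminorm
\[ N(x)=\inf\Big\{\sum_e\|y_e\|:\dv y=x\Big\}. \]

\begin{claim}
$N(x)\leq\gamma|V|\max_v\|x_v\|$ for every $x\in W$.
\end{claim}

\begin{proof}[Proof of the Claim]\renewcommand{\qedsymbol}{$\blacksquare$}
Choose a linear functional $\Lambda$ on $W$ with $|\Lambda|\leq N$ and $\Lambda(x)=N(x)$. Fix a vertex $o$ and define
\[ f(v)(a)=\Lambda(a1_{\{v\}}-a1_{\{o\}}),\qquad v\in V,\ a\in X. \]
If $u$ and $v$ are adjacent, then $N(a1_{\{u\}}-a1_{\{v\}})\leq\|a\|$. As $f(o)=0$, it follows that $f$ takes values in $X^*$ and is $1$-Lipschitz. Using twice that $\sum_vx_v=0$, we get
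\[ N(x)=\sum_vf(v)(x_v)=\sum_v\big(f(v)-\E f\big)(x_v)\leq\gamma|V|\max_v\|x_v\|.\qedhere \]
\end{proof}

Now let $F$ be quasi-linear on $X$ and let $x=\dv y$. At most $d$ edges meet each vertex, so \eqref{eq:kterms} gives
\[ F(x_v)\leq\sum_{e\text{ leaves }v}F(y_e)-\sum_{e\text{ enters }v}F(y_e)+d\,Q(F)\sum_{e\ni v}\|y_e\|. \]
When we add these inequalities over $v$, each $F(y_e)$ appears once with each sign and cancels. Taking the infimum over $y$ and using the Claim,
\begin{equation}\label{eq:flow}
\sum_vF(x_v)\leq2d\gamma\,Q(F)\,|V|\max_v\|x_v\|,\qquad x\in W.
\end{equation}

Finally, let $z_1,\dots,z_k$ be non-zero vectors with $\sum_iz_i=0$ and $\sum_i\|z_i\|=1$. Take $n=|V|$ large and put $n_i=\lfloor n\|z_i\|\rfloor$. For each $i$, place the vector $z_i/n_i$ at $n_i$ of the vertices, and place $0$ at those left over. The resulting family $x$ lies in $W$ and satisfies $\sum_vF(x_v)=\sum_iF(z_i)$. Moreover, $n\max_v\|x_v\|\to1$ as $n\to\infty$. Hence \eqref{eq:flow} yields $\sum_iF(z_i)\leq2d\gamma\,Q(F)$, and Lemma \ref{lem:HB} applies.

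The last assertion follows from (K1), since the dual of a quotient of $X$ is a subspace of $X^*$.
\end{proof}

\subsection{Balls which embed uniformly into Hilbert space}
The next lemma is essentially due to Ozawa \cite{Ozawa}; see also Mimura \cite{Mimura}. We prove it in the form that we need.

\begin{lemma}\label{lem:ozawa}
Let $\phi$ be an injective map from the unit ball of a normed space $Z$ into a Hilbert space, with $\phi$ and $\phi^{-1}$ uniformly continuous. Then $Z$ is $(\frac12,\gamma)$-concentrated, where $\gamma$ depends only on the two moduli of continuity.
\end{lemma}

\begin{proof}
Let $\omega$ be the modulus of continuity of $\phi$. Choose $\tau>0$ so that $\|\phi(a)-\phi(b)\|<\tau$ implies $\|a-b\|\leq\frac14$. Let $f$ be $1$-Lipschitz on a $\frac12$-expander, with $\E f=0$ and $R=\E\|f\|>0$. By \eqref{eq:poincare} applied to the real function $\|f(\cdot)\|$, we have $\E\big|\|f\|-R\big|\leq1$.

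The radial retraction $r$ onto the unit ball is $2$-Lipschitz. So $g=r(f/2R)$ is $(1/R)$-Lipschitz, and
\[ \E\Big\|\frac f{2R}-g\Big\|=\frac{\E(\|f\|-2R)_+}{2R}\leq\frac1{2R}. \]
Let $u,v$ be independent random vertices. By \eqref{eq:poincare},
\[ \E\|\phi(g(u))-\phi(g(v))\|^2\leq2\omega(1/R)^2. \]
Therefore $\|g(u)-g(v)\|>\frac14$ with probability at most $2\omega(1/R)^2/\tau^2$. Since $\|g(u)-g(v)\|\leq2$ always, and $R\leq\E\|f(u)-f(v)\|$, we obtain
\[ \frac12\leq\frac1R+\E\|g(u)-g(v)\|\leq\frac1R+\frac14+\frac{4\omega(1/R)^2}{\tau^2}. \]
The right-hand side tends to $\frac14$ as $R\to\infty$, so $R$ is bounded in terms of $\omega$ and $\tau$.
\end{proof}

\section{$C^*$-algebras}\label{sec:4}

\subsection{The $K$-space property}
Let $\M$ be a von Neumann algebra. Its predual is isometric to Haagerup's space $L_1(\M)$. The Mazur map, given in terms of the polar decomposition by $u|x|\mapsto u|x|^{1/2}$, sends the unit ball of $L_1(\M)$ onto that of the Hilbert space $L_2(\M)$. It is a uniform homeomorphism \cite{Raynaud}. More precisely, it is $\frac12$-H\"older and its inverse is Lipschitz, with constants independent of $\M$ \cite{Ricard}.

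\begin{thm}\label{thm:cstar}
There is an absolute constant $\kappa_0$ such that $\kappa(\mathcal A)\leq\kappa_0$ and $\kappa(\mathcal A_{sa})\leq\kappa_0$ for every $C^*$-algebra $\mathcal A$, where $\mathcal A_{sa}$ is the self-adjoint part. Every Banach space quotient of a $C^*$-algebra is a $K$-space.
\end{thm}

\begin{proof}
The space $\mathcal A^*$ is the predual of the von Neumann algebra $\mathcal A^{**}$. By Lemma \ref{lem:ozawa}, it is $(\frac12,\gamma)$-concentrated with $\gamma$ absolute. The dual of $\mathcal A_{sa}$ is isometric to the hermitian part of $\mathcal A^*$. Now apply Theorem \ref{thm:criterion}.
\end{proof}

\subsection{Approximately additive functions on projections}
Let $\Proj(\M)$ be the set of projections of $\M$. A function $m:\Proj(\M)\to\R$ is \emph{$\varepsilon$-additive} if
\[ |m(p+q)-m(p)-m(q)|\leq\varepsilon\qquad\text{whenever } pq=0. \]
The main result of this section is the following.

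\begin{thm}\label{thm:gleason}
There is an absolute constant $K$ with the following property. Let $\M$ be a von Neumann algebra with no direct summand of type $\mathrm I_2$, and let $m:\Proj(\M)\to\R$ be bounded and $\varepsilon$-additive. Then there is a bounded hermitian functional $\varphi$ on $\M$ such that
\[ |m(p)-\varphi(p)|\leq K\varepsilon,\qquad p\in\Proj(\M). \]
\end{thm}

The case $\varepsilon=0$ is the solution of the Mackey--Gleason problem by Bunce and Wright \cite{BW}, and we shall use it: \emph{on such an algebra, every bounded $0$-additive function on the projections extends to a bounded linear functional}.

The hypothesis on $m$ only concerns commuting projections, whereas Theorem \ref{thm:cstar} needs control of all sums. We bridge this gap by compactness. Fix Borel functions $b_j:[0,1]\to\{0,1\}$ with $t=\sum_{j\geq1}2^{-j}b_j(t)$. Necessarily $b_j(0)=0$ and $b_j(1)=1$. Given $m:\Proj(\M)\to[-1,1]$ with $m(0)=0$, define
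\[ F_m(x)=\sum_{j\geq1}2^{-j}\big(m(b_j(x_+))-m(b_j(x_-))\big),\qquad x\in\M_{sa},\ \|x\|=1. \]
This function is odd, so it has a homogeneous extension to $\M_{sa}$. It satisfies $|F_m(x)|\leq2\|x\|$, and $F_m(p)=m(p)$ for every projection $p$.

\begin{lemma}\label{lem:compact}
For every $\eta>0$ there is $\delta>0$ with the following property. If $\M$ has no summand of type $\mathrm I_2$ and $m:\Proj(\M)\to[-1,1]$ is $\delta$-additive with $m(0)=0$, then $Q(F_m)\leq\eta$.
\end{lemma}

\begin{proof}
Suppose not. Then there are such algebras $\M_k$, $(1/k)$-additive functions $m_k$ as above, and self-adjoint $x_k,y_k\in\M_k$ with $\|x_k\|+\|y_k\|=1$, such that $F_k=F_{m_k}$ satisfies
\begin{equation}\label{eq:bad}
|F_k(x_k+y_k)-F_k(x_k)-F_k(y_k)|>\eta.
\end{equation}
The $\ell_\infty$-sum $\mathcal N$ of the $\M_k$ is a von Neumann algebra with no summand of type $\mathrm I_2$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and put
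\[ \mu\big((p_k)_k\big)=\lim_{\mathcal U}m_k(p_k),\qquad (p_k)_k\in\Proj(\mathcal N). \]
This function is bounded and $0$-additive. By \cite{BW}, it extends to a bounded linear functional $\psi$ on $\mathcal N$.

\begin{claim}
$\psi(z)=\lim_{\mathcal U}F_k(z_k)$ for every self-adjoint $z=(z_k)_k\in\mathcal N$.
\end{claim}

\begin{proof}[Proof of the Claim]\renewcommand{\qedsymbol}{$\blacksquare$}
For $S\in\mathcal U$, the algebra $\{w\in\mathcal N:w_k=0\text{ for }k\in S\}$ is the closed span of its projections, and $\mu$ vanishes on them. Hence $\psi$ vanishes on this algebra. It follows that
\begin{equation}\label{eq:ideal}
|\psi(w)|\leq\|\psi\|\lim_{\mathcal U}\|w_k\|,\qquad w\in\mathcal N.
\end{equation}
Write $z_k=t_kz_k'$, where $t_k=\|z_k\|$ and $z_k'=0$ if $z_k=0$. Put $z'=(z_k')_k$ and $t=\lim_{\mathcal U}t_k$. Then $\psi(z)=t\psi(z')$ by \eqref{eq:ideal}.

Consider the projections $p_j=(b_j((z_k')_+))_k$ and $q_j=(b_j((z_k')_-))_k$ of $\mathcal N$. The series $z'=\sum_j2^{-j}(p_j-q_j)$ converges in norm. The series defining $F_k(z'_k)$ converge uniformly in $k$. Therefore
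\[ \psi(z')=\sum_j2^{-j}\big(\mu(p_j)-\mu(q_j)\big)=\lim_{\mathcal U}F_k(z_k'). \]
Multiplying by $t$ proves the Claim.
\end{proof}

Since $\psi$ is additive, the Claim contradicts \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gleason}]
We may assume $\varepsilon>0$. Note that $|m(0)|\leq\varepsilon$, and that $m$ remains $\varepsilon$-additive if we reset $m(0)=0$. We do so, at the cost of adding $1$ to $K$. Let $\delta$ be given by Lemma \ref{lem:compact} for $\eta=1/(4\kappa_0)$, and put
\[ D=\inf_\varphi\ \sup_{p\in\Proj(\M)}|m(p)-\varphi(p)|, \]
where $\varphi$ runs over the bounded hermitian functionals. This is finite because $m$ is bounded. We show that $D<\varepsilon/(2\delta)$.

Assume the contrary, and choose $\varphi$ with $\sup|m-\varphi|\leq2D$. The function $m'=(m-\varphi)/(2D)$ takes values in $[-1,1]$, vanishes at $0$ and is $\delta$-additive. Thus $Q(F_{m'})\leq1/(4\kappa_0)$. Theorem \ref{thm:cstar} provides a linear map $L$ on $\M_{sa}$ with
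\[ |F_{m'}(x)-L(x)|\leq\tfrac14\|x\|. \]
As $F_{m'}$ is bounded, so is $L$, and $L$ extends to a bounded hermitian functional. Evaluating at projections gives $\sup|m-\varphi-2DL|\leq D/2$. This contradicts the definition of $D$. Hence $K=1+1/(2\delta)$ works.
\end{proof}

\begin{remark}
Neither hypothesis can be dropped. On the $2\times2$ matrices, additivity only requires $m(0)=0$ and $m(p)+m(1-p)=m(1)$, so there are bounded additive functions which are not linear. On the $3\times3$ matrices, let $m(p)=\theta(p_{11})$ with $\theta:\R\to\R$ additive and discontinuous. Then $m$ is additive and at infinite distance from every linear functional. For $\M=\ell_\infty^n$, Theorem \ref{thm:gleason} is the theorem of Kalton and Roberts on set functions.
\end{remark}

\section{Banach lattices and their complemented subspaces}\label{sec:5}

Odell and Schlumprecht \cite{OS}, for spaces with an unconditional basis, and Chaatit \cite{Chaatit}, in general, proved the following; see also \cite[Chapter 9]{BL}. \emph{The unit ball of a separable Banach lattice of finite cotype is uniformly homeomorphic to the unit ball of a Hilbert space.}

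\begin{prop}\label{prop:lattice}
Every Banach lattice $Z$ of finite cotype is concentrated.
\end{prop}

\begin{proof}
Otherwise there are $1$-Lipschitz maps $f_k$ from $\frac12$-expanders into $Z$ with $\E\|f_k-\E f_k\|\to\infty$. Their ranges lie in a separable closed sublattice, which has finite cotype. This contradicts Lemma \ref{lem:ozawa} and the result just quoted.
\end{proof}

A complemented subspace of a Banach lattice may have a dual of finite cotype while the ambient lattice does not. The free Banach lattice removes this difficulty.

\begin{thm}\label{thm:lattice}
For a Banach space $E$, the following are equivalent:
\begin{enumerate}
\item[(i)] $E^*$ has finite cotype.
\item[(ii)] $\FBL[E]$ is a $K$-space.
\end{enumerate}
If $E$ is isomorphic to a complemented subspace of a Banach lattice, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $E$ is a $K$-space.
\end{enumerate}
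\end{thm}

\begin{proof}
Assume (i). By Section \ref{ssec:fbl}, $\FBL[E]$ is $p$-convex for some $p>1$. Its dual is then $q$-concave for some $q<\infty$, and so has finite cotype. By Proposition \ref{prop:lattice} and Theorem \ref{thm:criterion}, $\FBL[E]$ and all its quotients are $K$-spaces. In particular (ii) holds.

Suppose moreover that $i:E\to X$ and $P:X\to E$ are operators with $Pi=\operatorname{Id}_E$, where $X$ is a Banach lattice. If $\widehat\imath:\FBL[E]\to X$ extends $i$, then $P\widehat\imath$ maps $\FBL[E]$ onto $E$. So (iii) holds as well.

If (i) fails, then both $E$ and $\FBL[E]$ contain uniformly complemented copies of $\ell_1^n$. By (K2), neither is a $K$-space.
\end{proof}

\section{Hardy spaces}\label{sec:6}

\subsection{$H_\infty$ and the disc algebra}
Here $L_p$ is the complex space over the circle $\T$ with normalized measure, and $H_1^0$ consists of the functions in $H_1$ with mean zero. The dual of $L_1/H_1^0$ is $H_\infty$. We write $[f]$ for the class of $f\in L_1$ in this quotient.

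\begin{thm}\label{thm:L1H1}
The space $L_1/H_1^0$ is $(\frac1{72},27)$-concentrated.
\end{thm}

The idea is as follows. Representatives of two nearby classes may have very different moduli. However, they can be mixed analytically into a third representative, which is dominated by the geometric mean of majorants of the first two. On an expander, such a geometric mean forces uniform integrability.

The majorants come from Rubio de Francia's iteration. Using them to build analytic partitions of unity is a familiar device from the work of Bourgain \cite{Bourgain} and Kislyakov \cite{Kislyakov}.

\begin{lemma}\label{lem:majorant}
For every non-zero $f\in L_1$ there is $U\in H_2$ such that $W=\Re U$ satisfies
\[ |f|\leq W^2,\qquad W>0,\qquad |U|\leq3W\quad\text{a.e. on }\T,\qquad\|W\|_2^2\leq4\|f\|_1. \]
If $U_1$ and $U_2$ are two such functions, then $U_1/(U_1+U_2)\in H_\infty$.
\end{lemma}

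\begin{proof}
Let $\mathcal H$ be the conjugation operator, which is a contraction on $L_2$. Put
\[ w_0=|f|^{1/2},\qquad w_{k+1}=|\mathcal Hw_k|,\qquad W=\sum_{k\geq0}2^{-k}w_k. \]
Then $W\geq w_0$, $\|W\|_2\leq2\|w_0\|_2$ and $|\mathcal HW|\leq2W$. So $U=W+i\mathcal HW$ belongs to $H_2$ and $|U|\leq3W$. Since $U\neq0$, we have $W>0$ a.e.

Taking Poisson integrals, we get $0<|U|\leq3\Re U$ throughout the disc. Hence $U_1/(U_1+U_2)$ is analytic there and bounded by $3$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $W:V\to[0,\infty)$ and $g:V\to\mathbb C$ be functions on a $\lambda$-expander with $|g|\leq3W\cdot AW$. Then $\E|(A-\E)g|\leq9\lambda\,\E W^2$.
\end{lemma}

\begin{proof}
Since $AW=\E W+(A-\E)W$, we can write $g=a+b$ with
\[ |a|\leq3W\,\E W,\qquad |b|\leq3W\,|(A-\E)W|. \]
With norms taken in $L_p(V)$, the first part satisfies
\[ \|(A-\E)a\|_1\leq\lambda\|a\|_2\leq3\lambda\|W\|_2^2. \]
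For the second, the Cauchy--Schwarz inequality gives
\[ \|(A-\E)b\|_1\leq2\|b\|_1\leq6\|W\|_2\,\|(A-\E)W\|_2\leq6\lambda\|W\|_2^2.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L1H1}]
Let $v\mapsto z_v$ be a $1$-Lipschitz map from a $\lambda$-expander into $L_1/H_1^0$, where $\lambda=\frac1{72}$. Assume $\E z=0$ and put $R=\E\|z\|$. Choose non-zero $f_v\in L_1$ with $[f_v]=z_v$ and $\|f_v\|_1\leq\|z_v\|+1$. Let $U_v$ and $W_v$ be given by Lemma \ref{lem:majorant}, so that
\begin{equation}\label{eq:W}
\E_v\|W_v\|_2^2\leq4(R+1).
\end{equation}

For a vertex $v$ and a neighbour $u$ of $v$, set
\[ \theta=\frac{U_u}{U_u+U_v}\in H_\infty,\qquad g_{vu}=\theta f_v+(1-\theta)f_u. \]
We have $|\theta|\leq3W_u/(W_u+W_v)$ and $|1-\theta|\leq3W_v/(W_u+W_v)$. Therefore
\[ |g_{vu}|\leq3\,\frac{W_uW_v^2+W_vW_u^2}{W_u+W_v}=3W_uW_v. \]
On the other hand, $f_u-f_v=h+r$ with $h\in H_1^0$ and $\|r\|_1\leq2$. Then
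\[ g_{vu}=f_v+(1-\theta)h+(1-\theta)r, \]
and $(1-\theta)h\in H_1^0$. Hence $\|[g_{vu}]-z_v\|\leq6$.

Let $g_v$ be the mean of $g_{vu}$ over the neighbours $u$ of $v$. Then
\[ \|[g_v]-z_v\|\leq6,\qquad |g_v|\leq3W_v\cdot(AW)_v\quad\text{a.e. on }\T. \]
Apply Lemma \ref{lem:scalar} at almost every point of $\T$ and integrate. By \eqref{eq:W},
\[ \E_v\big\|((A-\E)g)_v\big\|_{L_1}\leq36\lambda(R+1)=\frac{R+1}2. \]
Since $\E z=0$, we have
\[ z=(z-Az)+(A-\E)(z-[g])+\big[(A-\E)g\big]. \]
At each vertex, the first term has norm at most $1$ and the second at most $12$. Thus $R\leq13+(R+1)/2$, that is, $R\leq27$.
\end{proof}

\begin{cor}\label{cor:Hinfty}
$H_\infty$, the disc algebra $A(\mathbb D)$ and all their quotients are $K$-spaces.
\end{cor}

\begin{proof}
By Theorem \ref{thm:criterion}, it suffices to see that both duals are concentrated. We have $H_\infty^*=(L_1/H_1^0)^{**}$. By local reflexivity, its finite-dimensional subspaces embed almost isometrically into $L_1/H_1^0$, so Theorem \ref{thm:L1H1} applies.

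By the F.~and M.~Riesz theorem, $A(\mathbb D)^*=M(\T)/H_1^0$. The Fej\'er means $\sigma_n$ induce contractions from this space into its subspace $L_1/H_1^0$. Since $\sigma_nz\to z$ weak$^*$, we have $\|\sigma_nz\|\to\|z\|$ for every $z$. Given a $1$-Lipschitz map $f$ into $A(\mathbb D)^*$, apply Theorem \ref{thm:L1H1} to $\sigma_nf$ and let $n\to\infty$.
\end{proof}

\subsection{The non-locally convex range}
Let $0<p<1$. Then $H_p$ is a $p$-convex quasi-Banach lattice under an unconditional basis, with the following description \cite{Woj,KLW}. Let $X_0$ be the space of finitely supported complex families $a=(a_J)$ indexed by the dyadic subintervals of $[0,1)$. Endow it with the $p$-norm
\[ \|a\|=\|S(a)\|_{L_p[0,1]},\qquad S(a)=\Big(\sum_J|a_J|^21_J\Big)^{1/2}. \]
Then $H_p$ is isomorphic to the completion of $X_0$.

For a dyadic interval $I$, let $X_I$ consist of the $a\in X_0$ supported on the subintervals of $I$, with the Hilbertian norm
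\[ |a|_I=|I|^{\frac1p-\frac12}\|S(a)\|_2. \]
By H\"older's inequality, $\|a\|\leq|a|_I$ on $X_I$. In this subsection, $C$ denotes constants depending only on $p$. We recall the usual atomic decomposition.

\begin{lemma}\label{lem:atoms}
Every $a\in X_0$ is a finite sum $\sum_ia_i$ with $a_i\in X_{I_i}$ and $\sum_i|a_i|_{I_i}^p\leq C\|a\|^p$.
\end{lemma}

\begin{proof}
Put $\Omega_k=\{S(a)>2^k\}$ for $k\in\mathbb Z$. Each $J$ with $a_J\neq0$ has a largest $k$ such that $|J\cap\Omega_k|>|J|/2$. Let $\mathcal B_k$ collect the intervals with that value of $k$. For a maximal interval $I$ of $\mathcal B_k$, let $a_{k,I}$ be the restriction of $a$ to $\{J\in\mathcal B_k:J\subseteq I\}$. These families add up to $a$.

Since $|J|\leq2|J\setminus\Omega_{k+1}|$ for $J\in\mathcal B_k$,
\[ \|S(a_{k,I})\|_2^2\leq2\int_{I\setminus\Omega_{k+1}}S(a)^2\leq8\cdot4^k|I|. \]
So $|a_{k,I}|_I^p\leq C2^{kp}|I|$. The maximal intervals of $\mathcal B_k$ have total length at most $2|\Omega_k|$, and $\sum_k2^{kp}|\Omega_k|\leq C\|a\|^p$.
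\end{proof}

\begin{thm}\label{thm:Hp}
For $0<p\leq\infty$, the space $H_p$ is a $K$-space if and only if $p\neq1$.
\end{thm}

\begin{proof}
The space $H_1$ contains a complemented copy of $\ell_1$, so it is not a $K$-space. For $1<p<\infty$, $H_p$ has non-trivial type and \cite{K78} applies. The case $p=\infty$ is Corollary \ref{cor:Hinfty}. Now let $0<p<1$, and let $F$ be quasi-linear on $X_0$ with $Q(F)\leq1$. By (K1), it suffices to find a linear map $L$ with $|F(a)-L(a)|\leq C\|a\|$.

The restriction of $F$ to $(X_I,|\cdot|_I)$ is quasi-linear with constant at most $1$. By \eqref{eq:poincare} and Theorem \ref{thm:criterion}, there are real-linear maps $L_I$ on $X_I$ with
\[ |F(a)-L_I(a)|\leq C|a|_I,\qquad a\in X_I. \]
If $\widehat J$ is the dyadic parent of $J$, then $|a|_{\widehat J}=2^{\frac1p-\frac12}|a|_J$ on $X_J$. Hence
\[ |L_{\widehat J}(a)-L_J(a)|\leq C|a|_J,\qquad a\in X_J. \]

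Define $L(a)=\sum_JL_J(a_Je_J)$, where $(e_J)$ are the unit vectors. Let $a^J$ be the restriction of $a$ to the subintervals of $J$. For $a\in X_I$ we have
\[ L_I(a)-L(a)=\sum_{J\subsetneq I}(L_{\widehat J}-L_J)(a^J). \]
Indeed, the sum telescopes when $a$ has a single non-zero coordinate, and both sides are additive. The Cauchy--Schwarz inequality over the $2^n$ intervals of the $n$-th generation below $I$ gives
\[ \sum_{\substack{J\subseteq I\\ |J|=2^{-n}|I|}}|a^J|_J\leq(2^{-n}|I|)^{\frac1p-\frac12}\,2^{n/2}\|S(a)\|_2=2^{-n(\frac1p-1)}|a|_I. \]
This is summable in $n$ because $p<1$. Therefore
\begin{equation}\label{eq:onatoms}
|F(a)-L(a)|\leq C|a|_I,\qquad a\in X_I.
\end{equation}

For general $a$ we use Kalton's argument for $\ell_p$ \cite{K78}. Write $a=\sum_{i=1}^na_i$ as in Lemma \ref{lem:atoms}. Give $a_i$ the weight $|a_i|_{I_i}^p$, and let $t^p$ be the total weight. Repeatedly replace the two lightest summands by their sum, adding their weights. The $p$-th power of the quasi-norm of a summand never exceeds its weight. When $j$ summands remain, the two lightest weigh at most $2t^p/j$ together, so merging them changes the sum of the values of $F$ by at most $(2/j)^{1/p}t$. Thus
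\[ \Big|F(a)-\sum_iF(a_i)\Big|\leq t\sum_{j\geq2}(2/j)^{1/p}\leq Ct. \]
Finally, $\sum_i|a_i|_{I_i}\leq t\leq C\|a\|$, and \eqref{eq:onatoms} gives $|F(a)-L(a)|\leq C\|a\|$.
\end{proof}

\section{Consequences and open questions}

\subsection{A Hahn--Banach theorem without convexity}
Combining the results above with (K3), we obtain the following.

\begin{cor}
Let $N$ be a closed subspace of a quasi-Banach space $Y$. Suppose that $Y/N$ is isomorphic to one of the following:
\begin{enumerate}
\item[(i)] a quotient of a $C^*$-algebra, of $H_\infty$ or of the disc algebra;
\item[(ii)] a complemented subspace $E$ of a Banach lattice, with $E^*$ of finite cotype;
\item[(iii)] $H_p$, with $0<p<1$.
\end{enumerate}
Then every continuous linear functional on $N$ extends continuously to $Y$. In cases \textup{(i)} and \textup{(ii)}, $Y$ is locally convex whenever $N$ is.
\end{cor}

\subsection{The constant in Theorem \ref{thm:gleason}}
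The constants in Theorem \ref{thm:cstar} and Corollary \ref{cor:Hinfty} can be computed from the proofs. The constant $K$ of Theorem \ref{thm:gleason} cannot, because Lemma \ref{lem:compact} is proved by compactness. An explicit value would be of interest even for matrices.

\subsection{Other spaces of analytic or smooth functions}
Theorem \ref{thm:L1H1} depends on having enough bounded analytic multipliers in one variable. We do not know whether the bidisc algebra, the ball algebra, $C^1(\T^2)$, or the algebra of upper triangular operators on $\ell_2$ is a $K$-space.

\subsection{Free quasi-Banach lattices}
Theorem \ref{thm:lattice} decides when $\FBL[E]$ is a $K$-space. We have no corresponding result for the free $p$-Banach lattices and free $p$-convex $p$-Banach lattices of \cite{STT}, with $0<p<1$. Duality is not available there, and Theorem \ref{thm:Hp} suggests looking for an atomic decomposition instead.

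\begin{thebibliography}{99}

\bibitem{ART} A. Avil\'es, J. Rodr\'iguez and P. Tradacete, \emph{The free Banach lattice generated by a Banach space}, J. Funct. Anal. 274 (2018), 2955--2977.

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol. 1}, Amer. Math. Soc., 2000.

\bibitem{Bourgain} J. Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. 152 (1984), 1--48.

\bibitem{BW} L. J. Bunce and J. D. M. Wright, \emph{The Mackey--Gleason problem}, Bull. Amer. Math. Soc. 26 (1992), 288--293.

\bibitem{CC} F. Cabello S\'anchez and J. M. F. Castillo, \emph{Homological methods in Banach space theory}, Cambridge Univ. Press, 2023.

\bibitem{Chaatit} F. Chaatit, \emph{On uniform homeomorphisms of the unit spheres of certain Banach lattices}, Pacific J. Math. 168 (1995), 11--31.

\bibitem{Gleason} A. M. Gleason, \emph{Measures on the closed subspaces of a Hilbert space}, J. Math. Mech. 6 (1957), 885--893.

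\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006), 439--561.

\bibitem{K78} N. J. Kalton, \emph{The three space problem for locally bounded $F$-spaces}, Compositio Math. 37 (1978), 243--276.

\bibitem{K03} N. J. Kalton, \emph{Quasi-Banach spaces}, Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1099--1130.

\bibitem{KLW} N. J. Kalton, C. Ler\'anoz and P. Wojtaszczyk, \emph{Uniqueness of unconditional bases in quasi-Banach spaces with applications to Hardy spaces}, Israel J. Math. 72 (1990), 299--311.

\bibitem{KPR} N. J. Kalton, N. T. Peck and J. W. Roberts, \emph{An $F$-space sampler}, Cambridge Univ. Press, 1984.

\bibitem{KR} N. J. Kalton and J. W. Roberts, \emph{Uniformly exhaustive submeasures and nearly additive set functions}, Trans. Amer. Math. Soc. 278 (1983), 803--816.

\bibitem{Kislyakov} S. V. Kislyakov, \emph{Interpolation of $H^p$-spaces: some recent developments}, Israel Math. Conf. Proc. 13 (1999), 102--140.

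\bibitem{Mimura} M. Mimura, \emph{Sphere equivalence, Banach expanders, and extrapolation}, Int. Math. Res. Not. (2015), 4372--4391.

\bibitem{OS} E. Odell and Th. Schlumprecht, \emph{The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{OTTT} T. Oikhberg, M. A. Taylor, P. Tradacete and V. G. Troitsky, \emph{Free Banach lattices}, J. Eur. Math. Soc.; arXiv:2210.00614.

\bibitem{Ozawa} N. Ozawa, \emph{A note on non-amenability of $\mathcal B(\ell_p)$ for $p=1,2$}, Internat. J. Math. 15 (2004), 557--565.

\bibitem{Raynaud} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory 48 (2002), 41--68.

\bibitem{Ribe} M. Ribe, \emph{Examples for the nonlocally convex three space problem}, Proc. Amer. Math. Soc. 73 (1979), 351--355.

\bibitem{Ricard} \'E. Ricard, \emph{H\"older estimates for the noncommutative Mazur maps}, Arch. Math. 104 (2015), 37--45.

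\bibitem{Roberts} J. W. Roberts, \emph{A nonlocally convex $F$-space with the Hahn--Banach approximation property}, Lecture Notes in Math. 604, Springer, 1977, 76--81.

\bibitem{STT} A. Salguero-Alarc\'on, P. Tradacete and N. Trejo-Arroyo, \emph{Free quasi-Banach lattices}, arXiv:2512.05273.

\bibitem{Woj} P. Wojtaszczyk, \emph{$H_p$-spaces, $p\leq1$, and spline systems}, Studia Math. 77 (1984), 289--320.

\end{thebibliography}

\end{document}
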